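\documentclass[11pt]{amsart}

\usepackage[a4paper,margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}

\begin{document}

\title[Harnack inequality up to the boundary]
{Harnack inequality up to the boundary for linearised Monge-Amp\`ere type equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Caffarelli-Guti\'errez Harnack inequality for linearised optimal
transport equations under the weak Ma-Trudinger-Wang condition A3w. The constants
depend on the density only through its upper and lower bounds. For the second
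boundary value problem the inequality holds up to the boundary of arbitrary
$c$-convex domains. We deduce a global H\"older estimate and a linear stability
estimate for transport potentials.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the linearisation of the Monge-Amp\`ere type equation
\begin{equation}\label{eq:MA}
 \det W=f\quad\hbox{in }\Omega,\qquad W=D^2u-A(x,Du)>0 .
\end{equation}
Here $A(x,p)=c_{xx}(x,Y(x,p))$ comes from a cost function $c$, the map $Y$ is
determined by $c_x(x,Y(x,p))=p$, and $T(x)=Y(x,Du(x))$ is the transport map.
With $(W^{ij})=W^{-1}$, the linearised operator is
\[
 \mathcal Lv=W^{ij}\bigl(v_{ij}-A_{ij,p_k}(x,Du)v_k\bigr).
\]
We assume only $\lambda\le f\le\Lambda$, so the eigenvalues of $W$ are not
controlled. We study $\mathcal L$ within the family of equations
\begin{equation}\label{eq:lin}
 \dv(aDv+F)+b\cdot Dv=0,\qquad M^{-1}W^{-1}\le a\le MW^{-1},\quad |b|\le M,
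\end{equation}
where $a$ is symmetric, $a$ and $b$ are measurable, and $F$ is a bounded vector
field. This family contains $\mathcal Lv=g$ for $g\in L^n$. It also contains the
equation for the variation of a transport potential.

For the cost $c(x,y)=x\cdot y$, Caffarelli and Guti\'errez \cite{CG} proved that
nonnegative solutions of $\mathcal Lv=0$ satisfy a Harnack inequality on interior
sections of $u$. Sobolev and Poincar\'e inequalities for this operator are due to
Tian and Wang \cite{TiW} and Maldonado \cite{Mal}. Boundary estimates with
Dirichlet data were obtained by Le and Savin \cite{LS}. H\"older estimates with a
right-hand side in divergence form were proved by Loeper \cite{Lo05} for densities
close to a constant, by Le \cite{Le18} in the plane, and recently by Cui, Gu, Le,
Wang and Zhou \cite{CGLWZ} in higher dimensions. For general costs, the regularity
of \eqref{eq:MA} is governed by the condition A3w \cite{MTW,TW,Lo09}. Under this
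condition the geometry of interior sections was developed in \cite{FKM,GK}.
Jiang, Liu, Lu and Sun \cite{JLLS} have now proved global $W^{2,p}$ and
$C^{2,\alpha}$ estimates for the Dirichlet problem. Their introduction describes
the corresponding work of Li, Wang and Wang on the second boundary value problem
in uniformly $c$-convex domains. Rakshit and Wu \cite[Section 4]{RW} asked whether
the Ma-Trudinger-Wang condition yields a Harnack inequality for the linearised
equation.

We show that A3w does yield such an inequality. For the second boundary value
problem it holds on all sections, including those which meet $\partial\Omega$,
and the domains need not be smooth or uniformly convex. To our knowledge this
boundary statement is new even for $c(x,y)=x\cdot y$. Our starting point is the
idea of \cite[Lemmas 2.1 and 2.6]{JLLS}: in canonical coordinates, A3w gives a
differential inequality along every line, and this makes the solution almost
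convex on each section, whatever the shape of the section. We apply the inequality
in both the source and the target variables, and we keep the matrix $W$ in it.

\subsection{The a priori class}

Let $\Omega,\Omega^*\subset\R^n$, $n\ge2$, be bounded domains, and let $c$ be of
class $C^4$ near $\overline\Omega\times\overline{\Omega^*}$. Our hypotheses are as
follows.
\begin{enumerate}
\item \textbf{(A1), (A2)} On $\overline\Omega\times\overline{\Omega^*}$, the maps
$y\mapsto c_x(x,y)$ and $x\mapsto c_y(x,y)$ are injective and $\det c_{xy}\ne0$.
By compactness these maps are uniformly bi-Lipschitz.
\item \textbf{(A3w)} $A_{ij,p_kp_l}(x,p)\xi_i\xi_j\eta_k\eta_l\ge0$ whenever
$\xi\cdot\eta=0$, $x\in\Omega$ and $p\in c_x(x,\Omega^*)$.
\item The sets $c_y(\Omega,y)$ and $c_x(x,\Omega^*)$ are convex for all
$y\in\overline{\Omega^*}$ and $x\in\overline\Omega$.
\item The function $u\in C^2(\Omega)$ satisfies $Du(x)\in c_x(x,\Omega^*)$ and
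\eqref{eq:MA}, with $0<\lambda\le f\le\Lambda$.
\end{enumerate}
Conditions (1)--(3) are symmetric in $x$ and $y$; see \cite{MTW,KM}. A constant is
\emph{universal} if it depends only on $n,\lambda,\Lambda,M,\|c\|_{C^4}$, the
bi-Lipschitz constants in (1), and the diameters and inradii of the two domains.
No modulus of continuity of $f$ or $D^2u$ enters.

For $x,z\in\Omega$ and $h>0$, put
\[
 \delta(x,z)=u(z)-u(x)-c(z,T(x))+c(x,T(x)),\qquad
 S_h(x)=\{z\in\Omega:\delta(x,z)<h\}.
\]
Fix a universal $H_0$ with $\delta<H_0/2$. We call $S_H(x_0)$ \emph{admissible} if
$H\le H_0$ and
\[
 \hbox{either}\quad S_H(x_0)\Subset\Omega\qquad\hbox{or}\quad T(\Omega)=\Omega^*.
\]
The second alternative is the second boundary condition.

Write $\Gamma(v)=W^{ij}v_iv_j$. For an open set $D\subset\Omega$, let $\HH(D)$
consist of the bounded $v\in H^1_{\rm loc}(D)$ with $\int_D\Gamma(v)<\infty$. A
\emph{solution} of \eqref{eq:lin} in $S_h(x_0)$ is a function $v\in\HH(S_h(x_0))$
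such that
\begin{equation}\label{eq:weak}
 \int(aDv+F)\cdot D\zeta=\int\zeta\,b\cdot Dv
\end{equation}
for every $\zeta\in\HH(\Omega)$ which vanishes outside $S_{h'}(x_0)$ for some
$h'<h$. The integrals converge by Lemma~\ref{lem:trace}. Test functions need not
vanish on $\partial\Omega$, so \eqref{eq:weak} includes the conormal condition
there. Solutions are continuous in the interior, since $a$ is locally uniformly
elliptic.

\subsection{Main results}

The first theorem treats interior and boundary sections together. The other two
are derived from it.

\begin{theorem}[Harnack inequality]\label{thm:1}
In the class of Section~1.1 there are universal constants $K,C>1$ and
$\alpha\in(0,\frac12]$ with the following property. If $S_H(x_0)$ is admissible,
$0<Kh\le H$, and $v\ge0$ is a solution of \eqref{eq:lin} in $S_{Kh}(x_0)$, then
\begin{equation}\label{eq:harnack}
 \sup_{S_h(x_0)}v\le C\Bigl(\inf_{S_h(x_0)}v+(h/H)^\alpha\|F\|_{L^\infty}\Bigr).
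\end{equation}
If $u\in C^3(\Omega)$, $S_H(x_0)\Subset\Omega$, and
$0\le v\in C^2(\overline{S_{Kh}(x_0)})$ satisfies $\mathcal Lv=g$, then
\eqref{eq:harnack} holds with $\|g\|_{L^n(S_{Kh}(x_0))}$ in place of
$\|F\|_{L^\infty}$.
\end{theorem}

\begin{theorem}[Global H\"older estimate]\label{thm:2}
In the class of Section~1.1, suppose that $T(\Omega)=\Omega^*$. There are universal
$\beta\in(0,1)$ and $C$ such that every solution of \eqref{eq:lin} in $\Omega$
satisfies
\[
 |v(x)-v(z)|\le C\|F\|_{L^\infty}|x-z|^\beta\qquad(x,z\in\Omega).
\]
\end{theorem}

For the last theorem, densities are extended by zero, and
\[
 \|g\|_*=\sup\Bigl\{\int g\zeta:\ \zeta\in W^{1,1}(\R^n),\ \|D\zeta\|_{L^1}\le1\Bigr\}.
\]
We denote the $\infty$-Wasserstein distance by $d_\infty$. The potential of a pair
of densities is the function $u$ with $\int_\Omega u=0$ whose map $T$ maximises the
total cost.

\begin{theorem}[Linear stability estimate]\label{thm:3}
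Suppose that one of the following holds.
\begin{enumerate}
\item[(i)] $c(x,y)=x\cdot y$, and $\Omega,\Omega^*$ are bounded convex domains.
\item[(ii)] The cost and the domains are smooth, conditions {\rm(1)--(3)} hold,
and the sets in {\rm(3)} are uniformly convex.
\end{enumerate}
For $i=0,1$, let $\rho_i$ and $\rho_i^*$ be measurable probability densities on
$\Omega$ and $\Omega^*$ with values in $[\lambda,\Lambda]$, and let $u_i$ be their
potential. Then, for universal $\gamma\in(0,1)$ and $C$,
\begin{equation}\label{eq:stab}
 \|u_1-u_0\|_{C^\gamma(\overline\Omega)}
 \le C\bigl(\|\rho_1-\rho_0\|_*+\|\rho_1^*-\rho_0^*\|_*\bigr).
\end{equation}
The right-hand side is at most
$C(d_\infty(\rho_0,\rho_1)+d_\infty(\rho_0^*,\rho_1^*))$, and also at most
$C(\|\rho_1-\rho_0\|_{L^n}+\|\rho_1^*-\rho_0^*\|_{L^n})$.
\end{theorem}

In particular, if densities in this class move with bounded velocity, then the
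potential is a Lipschitz function of time with values in
$C^\gamma(\overline\Omega)$. This carries the time regularity studied in
\cite{Lo05,Le18,CGLWZ} to general costs and up to the boundary. The stability
estimates of \cite{Be,DM} allow much more general targets, but their rates are
sublinear and are measured in integral norms.

For Theorem~\ref{thm:1}, the directional inequality has three uses. First, it shows
that the exponential of a normalised support remainder, plus a fixed quadratic, is a
bounded convex function whose Hessian dominates $W/h$. The Brascamp-Lieb inequality
\cite{BL}, which was applied to transport stability in \cite{DM}, then gives a
Poincar\'e inequality on every section. Second, together with a volume comparison,
it gives the engulfing property for admissible sections. For interior sections this
property is in \cite{FKM,GK}, and the boundary geometry for $x\cdot y$ goes back to
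Caffarelli \cite{Ca}. Third, in the target variable, it bounds the divergence of
$W^{-1}D_x\delta(x,x_0)$ from above. Cutoff functions have no pointwise energy bound
here, and we obtain instead an integral bound of the kind introduced by Barlow and
Bass \cite{BB}. The proof ends with De Giorgi's iteration, Moser's logarithmic
estimate \cite{Mo}, and a point selection argument as in \cite{DiB}.

For Theorem~\ref{thm:2}, we chain the Harnack inequality across $\Omega$. For
Theorem~\ref{thm:3}, we interpolate one marginal at a time and apply
Theorem~\ref{thm:2} to the derivative of the potential or of its dual.

Section~2 contains the geometry of sections, and Section~3 the energy inequalities.
Theorem~\ref{thm:1} is proved in Section~4. Theorems~\ref{thm:2} and~\ref{thm:3}
are proved in Section~5.

\section{Preliminary section estimates}

The letter $C$ denotes universal constants, and $\approx$ means comparability with
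such constants. We write $h\ll H$ when $h/H$ is below a sufficiently small universal
constant.

\subsection{The directional inequality}
Fix $y_0\in\Omega^*$. The \emph{canonical coordinates} with focus $y_0$ are
$q=c_y(x,y_0)$. In them $\Omega$ is convex. Let $x=X(q)$ be the inverse map and set
$\widehat W=DX^TW\,DX$. A \emph{mountain} is a function
$c(\cdot,y)-c(\cdot,y_0)+\hbox{constant}$, with $y\in\Omega^*$.

The next lemma is the inequality of \cite[Lemma 2.1]{JLLS}, with $\widehat W$
retained. For mountains it is a quantitative form of Loeper's maximum principle
\cite{Lo09,KM,GK}.

\begin{lemma}\label{lem:dir}
In canonical coordinates, $w=u-c(\cdot,y_0)+\hbox{\rm constant}$ and every mountain
$m$ satisfy, for all vectors $e$ and a universal $K_0$,
\begin{equation}\label{eq:dir}
 w_{ee}\ge\widehat W[e,e]-K_0|e||w_e|,\qquad m_{ee}\ge-K_0|e||m_e|.
\end{equation}
Let $\psi(t)$, $0\le t\le1$, be the restriction of $w$ or $m$ to a segment. If
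$\psi(0)\le k_0$, $\psi(1)\le k_1$ and $k_0\le k_1$, then
\begin{equation}\label{eq:chord}
 \psi(t)\le k_0+Ct(k_1-k_0),\qquad \psi(t)\le k_1-C^{-1}(1-t)(k_1-k_0).
\end{equation}
Moreover, if $\psi'(s)\ge0$, then $e^{Ct}\psi'(t)$ is nondecreasing on $[s,1]$.

The assertions about $m$ also hold for $y\mapsto c(z,y)-c(x,y)$ in the coordinates
$p=c_x(x,y)$, for any $x,z\in\Omega$.
\end{lemma}
\begin{proof}
Let $\widehat A(q,p)$ be the Hessian at $q$ of the mountain whose gradient at $q$ is
$p$. Then $D^2m=\widehat A(q,Dm)$ and $D^2w=\widehat W+\widehat A(q,Dw)$. We have
$\widehat A(q,0)=0$, and $\widehat A_p(q,0)=0$ because $c_y(X(q),y_0)$ is linear in
$q$. By (3), the domain of $\widehat A(q,\cdot)$ is convex. The tensor
$\widehat A_{pp}$ evaluated on $e,\eta$ equals $A_{pp}$ evaluated on
$DX\,e,\ DX^{-T}\eta$, so it satisfies A3w. In the formula
\[
 \widehat A(q,p)[e,e]=\int_0^1(1-t)\widehat A_{ij,p_kp_l}(q,tp)e_ie_jp_kp_l\,dt,
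\]
split $p$ into its components orthogonal and parallel to $e$. The purely orthogonal
term is nonnegative, and the others are bounded by $C|p||e||p\cdot e|$. As $|p|\le C$,
this proves \eqref{eq:dir}.

Thus $\psi''\ge-C_1|\psi'|$. The function $e^{-C_1t}\psi'$ is nondecreasing where
$\psi'<0$, so $\psi'$ stays nonnegative once it is nonnegative. From then on
$e^{C_1t}\psi'$ is nondecreasing. Hence $\psi$ decreases to its minimum and is
afterwards a nondecreasing convex function of
$\ell(t)=(1-e^{-C_1t})/(1-e^{-C_1})$. It follows that
$\psi\le(1-\ell)k_0+\ell k_1$, which gives \eqref{eq:chord}. The last assertion
follows from the symmetry of (1)--(3).
\end{proof}

Apply the lemma to $\delta(x,\cdot)$, with focus $T(x)$. On a segment starting at $x$
we have $\psi'(0)=0<\psi''(0)$, so $\psi$ is strictly increasing. Hence
$\delta(x,z)>0$ for $z\ne x$. By \eqref{eq:chord}, $S_h(x)$ is convex in these
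coordinates, and for $0<t\le1$ its dilation by $t/C$ about $x$ lies in $S_{th}(x)$.
Since $\Omega=S_{H_0}(x)$, every $S_h(x)$ with $h\le H_0$ contains a Euclidean ball
of radius $h/C$.

The map $T$ is injective, because $T(x)=T(z)$ implies $\delta(x,z)+\delta(z,x)=0$.
Differentiating $c_x(x,T)=Du$ gives $DT=c_{xy}^{-1}W$. We therefore have, for Borel
sets $E\subset\Omega$ and $0<t\le1$,
\begin{equation}\label{eq:basic}
 |T(E)|\approx|E|,\qquad |S_{th}(x)|\ge C^{-1}t^n|S_h(x)|,\qquad
 \delta(x,z)\le C|x-z|.
\end{equation}

\subsection{Engulfing}
\begin{lemma}\label{lem:engulf}
There is a universal $\theta\ge2$ such that, if $S_{2h}(x_0)$ is admissible and
$x_1\in S_h(x_0)$, then $S_{2h}(x_0)\subset S_{\theta h}(x_1)$.
\end{lemma}
\begin{proof}
Put $S=S_{2h}(x_0)$, $w=\delta(x_0,\cdot)$, $y_i=T(x_i)$, and
\[
 m_y(z)=c(z,y)-c(x_1,y)-c(z,y_0)+c(x_1,y_0).
\]
In the source we use canonical coordinates with focus $y_0$, translated so that $S$
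has its centroid at the origin. Then $-S\subset nS$. For $0<\tau\le\frac12$, let
$S^\tau=(1-\tau)S$. We claim that
\begin{equation}\label{eq:core}
 |m_y|\le Ch/\tau\quad\hbox{on }S,\qquad\hbox{for }y\in T(S^\tau).
\end{equation}
Let $y=T(x)$ with $x\in S^\tau$. The mountain $m=w-\delta(x,\cdot)$ differs from
$m_y$ by a constant. It is below $2h$ on $S$, and $m(x)\ge0$. For $z\in S$, the point
$z'=x+\frac\tau{n+1}(x-z)$ lies in $S$. The second inequality in \eqref{eq:chord} on
$[z,z']$ gives $0\le2h-C^{-1}\tau(2h-m(z))$. Thus $\osc_Sm\le Ch/\tau$, and
\eqref{eq:core} follows since $m_y(x_1)=0$.

In the target we use the coordinates $p=c_x(x_1,y)$. Consider
\[
 P=\{y\in\Omega^*:\ m_y\le2h-w(x_1)\ \hbox{on }S\}.
\]
For fixed $z$, the function $y\mapsto m_y(z)$ satisfies \eqref{eq:chord}. So $P$ is
convex. It contains $y_0$ and $y_1$, because $m_{y_0}=0$ and $m_{y_1}\le w-w(x_1)$.
By \eqref{eq:core} and the first inequality in \eqref{eq:chord}, it also contains the
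dilation of $T(S^{1/2})$ about $y_0$ by a small universal factor. Hence
$|P|\ge|S|/C$.

Next we show $P\subset T(S)$. Let $y\in P$. On $\Omega\cap\partial S$ we have
\begin{equation}\label{eq:rim}
 w-m_y\ge w(x_1)=(w-m_y)(x_1).
\end{equation}
If $S\Subset\Omega$, then $w-m_y$ has a minimum at some $x\in S$, and $T(x)=y$. If
$T(\Omega)=\Omega^*$, write $y=T(x)$. Then $w-m_y=\delta(x,\cdot)+\hbox{constant}$
strictly decreases along the segment with focus $y$ from $x_1$ to $x$. By
\eqref{eq:rim} this segment does not meet $\partial S$, so again $x\in S$.

The set $P'=\frac12(y_1+P)$ lies in $P\subset T(S)$, and $|P'|\ge|S|/C$. On the other
hand $|T(S\setminus S^\tau)|\le C\tau|S|$. For a small universal $\tau$ there is
therefore a point $y'\in P'\cap T(S^\tau)$. It is the midpoint of $y_1$ and a point of
$P$. For $z\in S$, \eqref{eq:core} and \eqref{eq:chord} give
\[
 -Ch\le m_{y'}(z)\le2h-C^{-1}(2h-m_{y_1}(z)).
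\]
Hence $m_{y_1}(z)\ge-Ch$, and $\delta(x_1,z)=w(z)-w(x_1)-m_{y_1}(z)\le Ch$.
\end{proof}

\begin{lemma}\label{lem:quasi}
There is a universal $\kappa\in(0,1)$ such that, if $S_H(x_0)$ is admissible and
$x,z,z'\in S_{\kappa H}(x_0)$, then
\begin{equation}\label{eq:quasi}
 S_{\kappa H}(x)\subset S_H(x_0),\qquad
 \delta(z,z')\le\theta\max\{\delta(x,z),\delta(x,z')\}.
\end{equation}
In particular $\delta(z,x)\le\theta\delta(x,z)$. If $\theta h<\kappa H$, then
\begin{equation}\label{eq:dual}
 S_{h/\theta}(x_0)\subset\{\delta(\cdot,x_0)<h\}\subset S_{\theta h}(x_0).
\end{equation}
\end{lemma}
\begin{proof}
Let $h_1=H/(2\theta^2)$ and $x\in S_{h_1}(x_0)$. Lemma~\ref{lem:engulf} gives
$x_0\in S_{\theta h_1}(x)$. Applying it again, with centre $x$, we obtain
\begin{equation}\label{eq:back}
 S_t(x)\subset S_{\theta t/2}(x_0)\qquad
 \hbox{if }t\ge H/\theta\hbox{ and }S_t(x)\hbox{ is admissible}.
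\end{equation}
If $T(\Omega)=\Omega^*$, this shows $S_{H/\theta}(x)\subset S_H(x_0)$. If
$S_H(x_0)\Subset\Omega$, let $t(x)$ be the minimum of $\delta(x,\cdot)$ on
$\partial S_H(x_0)$. The connected set $S_{t(x)}(x)$ lies in $S_H(x_0)$, so it is
admissible, and its closure meets $\partial S_H(x_0)$. By \eqref{eq:back},
$t(x)\notin[H/\theta,2H/\theta)$. Now $t$ is continuous on the connected set
$S_{h_1}(x_0)$ and $t(x_0)=H$. Hence $t(x)\ge2H/\theta$, and again
$S_{H/\theta}(x)\subset S_H(x_0)$.

Take $\kappa=1/(4\theta^2)$. For $x,z,z'\in S_{\kappa H}(x_0)$, the numbers
$\delta(x,z)$ and $\delta(x,z')$ are below $H/(4\theta)$, and $S_{H/\theta}(x)$ is
admissible. Lemma~\ref{lem:engulf} with centre $x$ gives the inequality in
\eqref{eq:quasi}. This implies the first inclusion in \eqref{eq:dual}.

For the second inclusion we show that $\{\delta(\cdot,x_0)<h\}$ is connected. Let $x$
belong to this set, and let $z\ne x$ lie on the segment with focus $T(x)$ from $x_0$
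to $x$. The mountain $\delta(x,\cdot)-\delta(z,\cdot)$ is negative at $x$ and positive
at $z$. By \eqref{eq:chord} it is positive at $x_0$, so $\delta(z,x_0)<h$. This proves
connectedness. By \eqref{eq:quasi} the set contains no point $z$ with
$\delta(x_0,z)=\theta h$, and the inclusion follows.
\end{proof}

We shall use the following consequence without comment. If $S_H(x_0)$ is admissible
and $h\ll H$, then every $x\in S_{Ch}(x_0)$ is the centre of the admissible section
$S_{\kappa H}(x)$. Any statement proved at $x_0$ is then available at $x$, with
$\kappa H$ in place of $H$.

\subsection{Change of centre}
The first step of the next proof adapts an argument of Forzani and Maldonado
\cite{FM}; see also \cite{FKM}.

\begin{lemma}\label{lem:decay}
There is a universal $\alpha\in(0,\frac12]$ such that, if $S_H(x)$ is admissible,
$r\le h\ll H$, $x'\in S_r(x)$ and $z\in S_h(x)$, then
\begin{equation}\label{eq:decay}
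 |\delta(x',z)-\delta(x,z)|\le C(r/h)^\alpha h,\qquad
 |T(x')-T(x)|\le C(r/H)^\alpha.
\end{equation}
\end{lemma}
\begin{proof}
Let $z_t$ be the segment with focus $T(x)$ from $x$ to $z$, and put
$\psi(t)=\delta(x,z_t)$. For fixed $t$, the function
$\chi(s)=\psi(s)-\delta(z_t,z_s)$ is the restriction of a mountain. It satisfies
$\chi(t)=\psi(t)$ and $\chi'(t)=\psi'(t)\ge0$. By \eqref{eq:quasi},
$\chi(0)\le-\psi(t)/\theta$. Lemma~\ref{lem:dir} gives $\chi'\le e^{Ct}\chi'(t)$ on
$[0,t]$, whence
\[
 (1+\theta^{-1})\psi(t)\le te^{Ct}\psi'(t).
\]
Define $\alpha$ by $(1-\alpha)^{-1}=1+(2\theta)^{-1}$. Then
$t^{-1/(1-\alpha)}\psi(t)$ is nondecreasing on a universal interval $(0,t_0]$, so
$\psi(t)\le Ct^{1/(1-\alpha)}h$. We may thus choose $t=C^{-1}(r/h)^{1-\alpha}$ with
$z_t\in S_r(x)$.

The mountain $m=c(\cdot,T(x'))-c(\cdot,T(x))$ satisfies
\begin{equation}\label{eq:three}
 \delta(x',\cdot)-\delta(x,\cdot)=\delta(x',x)+m(x)-m .
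\end{equation}
Evaluating at $z_t$ and using \eqref{eq:quasi}, we get $m(x)-m(z_t)\le\theta r$. If
$m(z)\le m(x)$, then \eqref{eq:chord} on the reversed segment gives
$m(x)-m(z_t)\ge C^{-1}t(m(x)-m(z))$. In every case $m(x)-m(z)\le Cr/t$. By
\eqref{eq:three}, $\delta(x',z)-\delta(x,z)\le C(r/h)^\alpha h$. The opposite bound
follows by exchanging $x$ and $x'$, since $x\in S_{\theta r}(x')$ and
$z\in S_{\theta h}(x')$.

Finally, let $h$ be the largest allowed multiple of $H$. By \eqref{eq:three},
$\osc_{S_h(x)}m\le C(r/H)^\alpha H$. This section contains a ball of radius $H/C$,
and $|Dm|\ge|T(x')-T(x)|/C$ everywhere. Following the gradient flow of $m$ from the
centre of the ball gives the second estimate.
\end{proof}

\section{Energy inequalities}

We now prove the inequalities for $\Gamma$ which replace uniform ellipticity. The
directional inequality in the source gives a Poincar\'e inequality, and the one in the
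target controls cutoff functions. A covering argument combines them into one
inequality with a small constant.

\subsection{The Poincar\'e inequality}
We use the Brascamp-Lieb inequality \cite[Theorem 4.1]{BL} in the following form. If
$O$ is a bounded convex domain, $\Psi\in C^2(\overline O)$ and $D^2\Psi>0$ on
$\overline O$, then for $v\in H^1(O)$,
\[
 \inf_{k\in\R}\int_O(v-k)^2e^{-\Psi}\le\int_O(D^2\Psi)^{-1}[Dv,Dv]\,e^{-\Psi}.
\]

\begin{lemma}\label{lem:poincare}
Let $S=S_h(x_0)$ be any section, let $v\in\HH(S)$, and let $v_S$ be the mean of $v$
on $S$. Then
\[
 \int_S(v-v_S)^2\le Ch\int_S\Gamma(v).
\]
\end{lemma}
\begin{proof}
In canonical coordinates with focus $T(x_0)$, put $U=\delta(x_0,\cdot)/h$ and
$\Psi=\exp U+K_0^2|q|^2$. On the convex set $S$ we have $1\le\exp U\le3$ and
$1\le\Psi\le C$. By \eqref{eq:dir},
\[
 \Psi_{ee}\ge(\exp U)\bigl(h^{-1}\widehat W[e,e]-K_0|e||U_e|+U_e^2\bigr)+2K_0^2|e|^2
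 \ge h^{-1}\widehat W[e,e].
\]
Hence $(D^2\Psi)^{-1}[D_qv,D_qv]\le h\Gamma(v)$. Apply the Brascamp-Lieb inequality
on convex domains exhausting $S$. The weight $e^{-\Psi}$ and the Jacobian of the
coordinates are comparable to one.
\end{proof}

\subsection{Cutoff functions}
Let $d=\dist(\cdot,\partial\Omega)$ and $\chi_k=\min\{1,(kd-1)_+\}$. By (1) and (3),
$\Omega$ is the image of a ball under a map with universal bi-Lipschitz constants.
Therefore
\begin{equation}\label{eq:layer}
 \int_\Omega|g||D\chi_k|\le C\|g\|_{W^{1,1}(\Omega)}.
\end{equation}

\begin{lemma}\label{lem:trace}
We have $\int_\Omega\tr W\le C$, and hence $\HH(D)\subset W^{1,1}(D)$. If
$v\in\HH(\Omega)$, $y_0\in\Omega^*$, and $|T-y_0|\le\omega\le C$ on $\{v\ne0\}$, then
\[
 \int v^2\tr W\le C\omega^2\int\Gamma(v)+C\int v^2.
\]
\end{lemma}
\begin{proof}
The field $V=Du-c_x(\cdot,y_0)$ satisfies $|V|\le C|T-y_0|$ and $\dv V\ge\tr W-C$.
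Multiply by $\chi_k$, integrate by parts and use \eqref{eq:layer}. This gives
$\int\tr W\le C$, and the inclusion follows from $|Dv|^2\le\Gamma(v)\tr W$. With
$\chi_kv^2$ in place of $\chi_k$ we obtain
\[
 \int v^2\tr W\le C\omega\int|v|\bigl(\Gamma(v)\tr W\bigr)^{1/2}+C\int v^2.
\]
Cauchy's inequality finishes the proof.
\end{proof}

\begin{lemma}\label{lem:cutoff}
Let $x_0\in\Omega$, $\ell>0$ and $\phi=(\ell-\delta(\cdot,x_0))_+$. Then
$\phi\in\HH(\Omega)$. If $D$ is an open set containing $\{\delta(\cdot,x_0)\le\ell\}$
and $v\in\HH(D)$, then
\begin{equation}\label{eq:cutoff}
 \int v^2\Gamma(\phi)\le C\int\bigl(\phi^2\Gamma(v)+v^2\phi+v^2\phi^2\tr W\bigr).
\end{equation}
\end{lemma}
\begin{proof}
Put $\Phi(x,p)=c(x,Y(x,p))-c(x_0,Y(x,p))$ and $\xi(x)=\Phi_p(x,Du(x))$. Explicitly,
$\xi(x)=\Xi(x,T(x))$, where
\[
 \Xi(x,y)=c_{xy}(x,y)^{-T}\bigl(c_y(x,y)-c_y(x_0,y)\bigr).
\]
From $Du=c_x(x,T)$ and $DT=c_{xy}^{-1}W$ we get $D_x\delta(x,x_0)=W\xi$. Thus, on
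$\{\phi>0\}$,
\[
 \Gamma(\phi)=W[\xi,\xi]=-\xi\cdot D\phi,\qquad
 |\xi\cdot Dv|^2\le\Gamma(\phi)\Gamma(v).
\]
The last assertion of Lemma~\ref{lem:dir}, applied to $-\Phi(x,\cdot)$, says that
$\Phi_{pp}[e,e]\le K_0|e||\xi\cdot e|$. Sum this over an orthonormal eigenbasis of
$W$, with the eigenvalues as weights. We find
\begin{equation}\label{eq:div}
 \dv\xi\le C+\tr(\Phi_{pp}W)\le C+K_0\bigl(W[\xi,\xi]\tr W\bigr)^{1/2}.
\end{equation}

We also have $\xi\cdot Dd\le Cd$ almost everywhere. Indeed, let $d$ be differentiable
at $x$, let $z$ be the nearest boundary point, and put $y=T(x)$ and $e=Dd(x)$. The
convex set $c_y(\Omega,y)$ contains the image of the ball $B_{d(x)}(x)$. Its supporting
half-space at $c_y(z,y)$ is therefore
$c_y(z,y)+c_{xy}(z,y)^T\{\eta:\eta\cdot e\ge0\}$. This half-space contains
$c_y(x_0,y)$, which means that $\Xi(z,y)\cdot e\le0$. The claim follows because $\Xi$
is Lipschitz. Consequently $\xi\cdot D\chi_k\le C\mathbf 1_{\{d<2/k\}}$.

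The divergence of $\chi_kv^2\phi\,\xi$ has integral zero, so
\[
 \int\chi_kv^2\Gamma(\phi)=\int\chi_k\bigl(2v\phi\,\xi\cdot Dv+v^2\phi\dv\xi\bigr)
 +\int v^2\phi\,\xi\cdot D\chi_k .
\]
Insert \eqref{eq:div}, and absorb the factors $\Gamma(\phi)^{1/2}$ into the left-hand
side by Cauchy's inequality. The last integral has nonpositive upper limit as
$k\to\infty$. This proves \eqref{eq:cutoff}. The choice $v=1$ shows that
$\phi\in\HH(\Omega)$.
\end{proof}

\subsection{An inequality with a small constant}
Let $S_H(x_0)$ be admissible and $h\ll H$. Write $S_h=S_h(x_0)$, and set
\begin{equation}\label{eq:mu}
 \begin{gathered}
 \sigma=\frac{\delta(\cdot,x_0)}{\theta h},\qquad D_s=\{\sigma<s\},\qquad
 \omega=(h/H)^\alpha,\\
 d\mu=\bigl(h^{-1}+\omega^{-2}\tr W+\Gamma(\sigma)\bigr)\,dx .
 \end{gathered}
\end{equation}
By \eqref{eq:dual}, $S_h\subset D_1\subset D_4\subset S_{4\theta^2h}$.

\begin{proposition}\label{prop:small}
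There is a universal $\varepsilon_*>0$ with the following property. If
$1\le s<t\le4$, $0<\varepsilon\le\varepsilon_*(t-s)^{1/\alpha}$ and $v\in\HH(D_t)$,
then
\begin{equation}\label{eq:small}
 \int_{D_s}v^2\,d\mu\le C\varepsilon^{2\alpha}
 \int_{D_t}\Bigl(\Gamma(v)+\frac{v^2}{\varepsilon h}\Bigr)dx .
\end{equation}
If in addition $|D_t\cap\{v\ne0\}|\le\varepsilon_*\varepsilon^n|S_h|$, then
\begin{equation}\label{eq:FK}
 \int_{D_s}v^2\,d\mu\le C\varepsilon^{2\alpha}\int_{D_t}\Gamma(v)\,dx .
\end{equation}
\end{proposition}
\begin{proof}
Put $r=\varepsilon h$. For $x\in D_4$ we have $S_h\subset S_{Ch}(x)$, so
\eqref{eq:basic} gives
\begin{equation}\label{eq:vol}
 |S_{r/\theta^2}(x)|\ge C^{-1}\varepsilon^n|S_h|.
\end{equation}
Choose a maximal family of disjoint sections $S_{r/\theta^2}(x_i)$ with
$x_i\in D_s$. By \eqref{eq:quasi}, the sets $\{\delta(\cdot,x_i)<r\}$ cover $D_s$.
Let $B_i=S_{3\theta r}(x_i)$. If $z\in B_i$, then $S_{r/\theta^2}(x_i)$ lies in
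$S_{Cr}(z)$ and has comparable volume, by \eqref{eq:quasi} and \eqref{eq:basic}. The
overlap of the $B_i$ is therefore universally bounded. Lemma~\ref{lem:decay} gives
\[
 \osc_{B_i}\sigma\le C\varepsilon^\alpha,\qquad
 |T-T(x_i)|\le C\varepsilon^\alpha\omega\quad\hbox{on }B_i .
\]
In particular $B_i\subset D_t$ when $\varepsilon_*$ is small.

Set
\[
 v_i=v\,\bigl(2-\delta(\cdot,x_i)/r\bigr)_+,\qquad
 E_i=\int_{B_i}\bigl(\Gamma(v)+v^2/r\bigr).
\]
By \eqref{eq:dual}, $B_i$ contains $\{\delta(\cdot,x_i)\le2r\}$, so
$v_i\in\HH(\Omega)$. Lemma~\ref{lem:cutoff} with centre $x_i$, and
Lemma~\ref{lem:trace}, give
\[
 \int\Gamma(v_i)\le CE_i+C\int v_i^2\tr W,\qquad
 \int v_i^2\tr W\le C\varepsilon^{2\alpha}\omega^2\int\Gamma(v_i)+CrE_i .
\]
For small $\varepsilon_*$ these imply $\int\Gamma(v_i)\le CE_i$. As $2\alpha\le1$, we
have $\varepsilon\le\varepsilon^{2\alpha}$ and $r\omega^{-2}\le\varepsilon H_0$. Hence
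\[
 \int v_i^2\bigl(h^{-1}+\omega^{-2}\tr W\bigr)\le C\varepsilon^{2\alpha}E_i .
\]
Now apply Lemma~\ref{lem:cutoff} to $v_i$, with centre $x_0$ and
$\ell=\sup_{B_i}\delta(\cdot,x_0)+\varepsilon^\alpha h$. Since
$0<\phi\le C\varepsilon^\alpha h$ on $B_i$, we obtain
\[
 \int v_i^2\Gamma(\sigma)\le C\varepsilon^{2\alpha}\int\bigl(\Gamma(v_i)+v_i^2\tr W\bigr)
 +\frac Ch\int v_i^2\le C\varepsilon^{2\alpha}E_i .
\]
As $v^2\le\sum_iv_i^2$ on $D_s$, summation proves \eqref{eq:small}. Under the
additional hypothesis, \eqref{eq:vol} shows that $v$ vanishes on at least half of each
$B_i$. Lemma~\ref{lem:poincare} then gives $E_i\le C\int_{B_i}\Gamma(v)$, and
\eqref{eq:FK} follows.
\end{proof}

\section{The Harnack inequality}

The measure $\mu$ dominates all the error terms produced by cutoff functions, by the
drift $b$ and by the field $F$. We run De Giorgi's iteration with respect to $\mu$ for
the logarithm of a solution. The resulting lower bound gives first the decay of
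oscillation and then Theorem~\ref{thm:1}.

\subsection{Lower bounds and oscillation}
Let $K_1=32\theta^4$.

\begin{lemma}\label{lem:growth}
Let $S_H(x_0)$ be admissible, $h\ll H$, and let $v\ge0$ be a solution of
\eqref{eq:lin} in $S_{K_1h}(x_0)$. Suppose that $v\ge m>0$ on a subset of $S_h$ of
measure at least $\nu|S_h|$, where $\nu>0$. Then
\[
 m\le C_\nu\Bigl(\inf_{S_h}v+(h/H)^\alpha\|F\|_{L^\infty}\Bigr),
\]
where $C_\nu$ depends only on $\nu$ and universal constants.
\end{lemma}
\begin{proof}
We use the notation \eqref{eq:mu}. Take any $G>\omega\|F\|_{L^\infty}$, and let
$S=S_{4\theta^2h}$. Put $Z=\bar z-\log(v+G)$, where $\bar z$ is the mean of
$\log(v+G)$ on $S$. The field $\widetilde F=F/(v+G)$ satisfies
$|\widetilde F|\le\omega^{-1}$. For $\zeta\ge0$, testing \eqref{eq:weak} with
$\zeta/(v+G)$ gives
\[
 \int(aDZ-\widetilde F)\cdot D\zeta+\int\zeta\,aDZ\cdot DZ
 =\int\zeta(\widetilde F+b)\cdot DZ .
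\]
Since $|DZ|^2\le\Gamma(Z)\tr W$, it follows that
\begin{equation}\label{eq:log}
 \int(aDZ-\widetilde F)\cdot D\zeta+C^{-1}\int\zeta\,\Gamma(Z)\le C\int\zeta\,d\mu .
\end{equation}

Choose $\zeta=\eta^2$ with $\eta=\min\{1,(2-\sigma)_+\}$. Cauchy's inequality, and
\eqref{eq:small} for the constant function, give
$\int_{S_h}\Gamma(Z)\le C\mu(D_2)\le C|S_h|/h$. The same argument applies at the height
$4\theta^2h$ and bounds $\int_S\Gamma(Z)$. By Lemma~\ref{lem:poincare} and
\eqref{eq:small} with a fixed $\varepsilon$,
\begin{equation}\label{eq:start}
 \int_S\bigl(h\Gamma(Z)+Z^2\bigr)\le C|S_h|,\qquad
 \int_{D_2}Z^2\,d\mu\le C|S_h|/h .
\end{equation}
The first bound and the hypothesis on $v$ imply $\bar z\ge\log m-C\nu^{-1/2}$. It
remains to prove that $Z\le C$ in $D_1$.

For $L\ge1$ and $j\ge0$, set
\[
 \begin{gathered}
 k_j=L(1-2^{-j}),\qquad s_j=1+2^{-j},\qquad t_j=(s_j+s_{j+1})/2,\\
 Z_j=(Z-k_j)_+,\qquad I_j=\int_{D_{s_j}}Z_j^2\,d\mu,\qquad
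 A_j=D_{s_j}\cap\{Z>k_{j+1}\}.
 \end{gathered}
\]
Then $h^{-1}|A_j|\le\mu(A_j)\le4^{j+1}L^{-2}I_j$. Let $\eta$ be the piecewise linear
function of $\sigma$ which equals one on $D_{t_j}$ and zero outside $D_{s_j}$. It
satisfies $\Gamma(\eta)\le C4^j\Gamma(\sigma)$. Taking $\zeta=\eta^2Z_{j+1}$ in
\eqref{eq:log}, we obtain
\[
 \int_{D_{t_j}}\Gamma(Z_{j+1})\le C4^jI_j+C\mu(A_j)\le C4^jI_j .
\]
Let $\varepsilon_j=\varepsilon_02^{-j/\alpha}$, where
$\varepsilon_0\le4^{-1/\alpha}\varepsilon_*$. If
\begin{equation}\label{eq:ind}
 4^{j+1}hI_j\le\varepsilon_*\varepsilon_j^nL^2|S_h|,
\end{equation}
then \eqref{eq:FK} applies to $Z_{j+1}$ on $D_{s_{j+1}}\subset D_{t_j}$ with
$\varepsilon=\varepsilon_j$. It gives $I_{j+1}\le C\varepsilon_0^{2\alpha}I_j$. Fix
$\varepsilon_0$ so that this factor is at most $2^{-2-n/\alpha}$. Then \eqref{eq:ind}
passes from $j$ to $j+1$. By \eqref{eq:start} it holds for $j=0$ with a universal $L$.
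Hence $I_j\to0$ and $Z\le L$ in $D_1$. Let $G$ decrease to $\omega\|F\|_{L^\infty}$ to
conclude.
\end{proof}

\begin{lemma}\label{lem:osc}
There is a universal $\beta\in(0,\alpha)$ such that, if $S_H(x_0)$ is admissible,
$r\le h\le H$, and $v$ is a solution of \eqref{eq:lin} in $S_h(x_0)$, then
\[
 \osc_{S_r(x_0)}v\le C(r/h)^\beta
 \Bigl(\osc_{S_h(x_0)}v+(h/H)^\alpha\|F\|_{L^\infty}\Bigr).
\]
\end{lemma}
\begin{proof}
Let $r\ll h$. Consider $v-\inf v$ and $\sup v-v$, with the extrema taken over
$S_{K_1r}$. Both are nonnegative solutions, with fields $\pm F$. One of them is at
least $\frac12\osc_{S_{K_1r}}v$ on half of $S_r$. Lemma~\ref{lem:growth} gives
\[
 \osc_{S_r}v\le(1-C^{-1})\osc_{S_{K_1r}}v+(r/H)^\alpha\|F\|_{L^\infty}.
\]
Iteration proves the estimate for $r\ll h$. For the remaining $r$ it is trivial.
\end{proof}

\subsection{The upper bound}
\begin{proof}[Proof of Theorem~\ref{thm:1}]
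We keep the notation \eqref{eq:mu}. All the sections used below have centres in $D_2$
and heights at most $Ch$. For a large universal $K$ we have $h\ll H$, and these
sections lie in $S_{Kh/2}(x_0)$. Put $G=\omega\|F\|_{L^\infty}$ and
$I=\inf_{S_h}v+G$.

Let $x\in D_2$. By Lemma~\ref{lem:growth} and \eqref{eq:basic},
$\inf_{S_r(x)}v+G\le C(\inf_{S_{2r}(x)}v+G)$ for $r\le Ch$. We repeat this until the
section contains $S_h$. With a universal $N$, this gives
\begin{equation}\label{eq:expand}
 \inf_{S_r(x)}v\le C(h/r)^NI\qquad(0<r\le h).
\end{equation}

On $D_2$ define $\varepsilon(x)=\varepsilon_1(2-\sigma(x))^{1/\alpha}$. By
\eqref{eq:decay}, a small universal $\varepsilon_1$ ensures that
$2-\sigma\ge\frac12(2-\sigma(x))$ on $S_{\varepsilon(x)h}(x)$. Choose $x\in D_2$ at
which $\varepsilon^Nv$ is at least half of its supremum, and put $r=\varepsilon(x)h$.
Then $v\le Cv(x)$ on $S_r(x)$. By Lemma~\ref{lem:osc}, $v\ge\frac12v(x)-G$ on
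$S_{r/C}(x)$ for a sufficiently large universal $C$. Now \eqref{eq:expand} yields
$\varepsilon(x)^Nv(x)\le CI$. Since $\varepsilon\ge\varepsilon_1$ on $S_h$, this
proves \eqref{eq:harnack}.

For the second assertion, let $J=|\det DT|=\det W/|\det c_{xy}(x,T)|$, so that
$J\approx1$. Replace $u$ locally by $u+tv$ and differentiate at $t=0$. As
$\dot T=c_{xy}^{-1}Dv$ and the cofactor matrix of $DT$ is divergence free, we have
\[
 \dot J=\dv\bigl(J(DT)^{-1}\dot T\bigr)=\dv(JW^{-1}Dv).
\]
The second expression for $J$ gives $\dot J=J(\mathcal Lv-b_0\cdot Dv)$, where
$b_0=D_p\log|\det c_{xy}(x,Y(x,p))|$ at $p=Du$ is bounded. Therefore
\[
 \dv(JW^{-1}Dv)+Jb_0\cdot Dv=Jg .
\]
By the Sobolev inequality, $|\int Jg\zeta|\le C\|g\|_{L^n}\|D\zeta\|_{L^1}$ for
$\zeta$ with compact support in $S_{Kh}(x_0)$. The Hahn-Banach theorem provides $F$
with $\dv F=-Jg$ and $\|F\|_{L^\infty}\le C\|g\|_{L^n}$. So $v$ solves an equation of
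the form \eqref{eq:lin}.
\end{proof}

\section{The global H\"older and stability estimates}

From now on $T(\Omega)=\Omega^*$, so that $\Omega=S_{H_0}(x)$ is admissible for every
$x\in\Omega$. We first remove the oscillation from the right-hand side of
Lemma~\ref{lem:osc}. We then apply the result along a path of smooth transport
problems.

\subsection{The linear equation}
\begin{proof}[Proof of Theorem~\ref{thm:2}]
Subtracting a constant, we may assume $\inf_\Omega v=0$. Let $h=H_0/K$. Any two points
of $\Omega$ are joined in $\Omega$ by a curve of length at most $C$. By
\eqref{eq:basic}, they are joined by a chain of at most $C$ points, each of which lies
in the section of height $h$ centred at the preceding one. Theorem~\ref{thm:1} along
such chains gives $\sup_\Omega v\le C\|F\|_{L^\infty}$. Lemma~\ref{lem:osc}, with
$h=H=H_0$ and $r=2\delta(x,z)$, now gives
\[
 |v(x)-v(z)|\le C\|F\|_{L^\infty}\delta(x,z)^\beta\le C\|F\|_{L^\infty}|x-z|^\beta .
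 \qedhere
\]
\end{proof}

\subsection{Dependence on the marginals}
\begin{lemma}\label{lem:norm}
Let $\rho_0,\rho_1\le\Lambda$ be probability densities on $\Omega$. Then
\[
 \|\rho_1-\rho_0\|_*\le C\min\bigl\{\|\rho_1-\rho_0\|_{L^n},\,d_\infty(\rho_0,\rho_1)\bigr\}.
\]
Moreover, there is a field $F$ with $\|F\|_{L^\infty}\le C\|\rho_1-\rho_0\|_*$ such that
$\int_\Omega(\rho_1-\rho_0)\zeta=\int_\Omega F\cdot D\zeta$ for all
$\zeta\in W^{1,1}(\Omega)$.
\end{lemma}
\begin{proof}
The Sobolev inequality gives $\|g\|_*\le C\|g\|_{L^n}$ for every $g\in L^n(\R^n)$. Let
$r>d_\infty(\rho_0,\rho_1)$, and let $\zeta_r$ be the mollification of $\zeta$ at scale
$r$. Then $\|\zeta-\zeta_r\|_{L^1}\le r\|D\zeta\|_{L^1}$, and for $|x-z|\le r$,
\[
 |\zeta_r(x)-\zeta_r(z)|\le Cr^{1-n}\int_{B_{2r}(x)}|D\zeta|.
\]
Integrate this against a coupling supported in $\{|x-z|\le r\}$. We obtain
$\int(\rho_1-\rho_0)\zeta\le C\Lambda r\|D\zeta\|_{L^1}$, which proves the first
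assertion.

If $\zeta\in W^{1,1}(\Omega)$, then $\zeta-\zeta_\Omega$ has an extension to $\R^n$
whose $W^{1,1}$ norm is at most $C\|D\zeta\|_{L^1(\Omega)}$. As $\rho_1-\rho_0$ has
integral zero, the Hahn-Banach theorem gives $F$.
\end{proof}

We use the following theorem of Trudinger and Wang \cite{TW}. In case (ii) of
Theorem~\ref{thm:3}, if the densities are smooth and positive up to the boundary, then
the potential belongs to $C^3(\overline\Omega)$, $W>0$ on $\overline\Omega$, and $T$ is
a diffeomorphism of $\overline\Omega$ onto $\overline{\Omega^*}$.

\begin{proof}[Proof of Theorem~\ref{thm:3}]
Assume first (ii), with smooth densities. By the triangle inequality we may change one
marginal at a time. Suppose that $\rho_0^*=\rho_1^*=\rho^*$. Let
$\rho_t=(1-t)\rho_0+t\rho_1$, and let $u_t$ be the potential of $(\rho_t,\rho^*)$. Its
determinant is $|\det c_{xy}|\rho_t/\rho^*(T_t)$, so $u_t$ belongs to the class of
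Section~1.1 with uniform constants.

The map $t\mapsto u_t$ is of class $C^1$ with values in $C^{2,1/2}(\overline\Omega)$.
To see this, extend $\rho^*$ smoothly, take a defining function $\varphi$ of
$\Omega^*$, and consider the problem
\[
 \log\bigl(\rho^*(T)|\det DT|\bigr)=\log\rho_t+s\ \hbox{ in }\Omega,\qquad
 \varphi(T)=0\ \hbox{ on }\partial\Omega,\qquad \int_\Omega u=0
\]
for $(u,s)\in C^{2,1/2}(\overline\Omega)\times\R$. At $(u_t,0)$ the linearised interior
operator is $\rho_t^{-1}\dv(\rho_tW^{-1}Dv)-\dot s$. The linearised boundary operator is
$W^{-1}D(\varphi\circ T)\cdot Dv$, a nonvanishing multiple of the conormal derivative.
This Neumann problem is uniquely solvable, so the implicit function theorem applies.
The maps of the nearby solutions are diffeomorphisms onto $\overline{\Omega^*}$, and
the equality of masses forces $s=0$. These maps are optimal because $\delta\ge0$, so
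the solutions are the potentials.

For $\eta\in C^1(\overline{\Omega^*})$, differentiate the identity
$\int\eta(T_t)\rho_t=\int\eta\rho^*$ in $t$. With $\zeta=\eta\circ T_t$ we have
$D\eta(T_t)\cdot\dot T_t=W^{-1}D\dot u_t\cdot D\zeta$. Hence, with $F$ from
Lemma~\ref{lem:norm},
\[
 \int_\Omega\bigl(\rho_tW^{-1}D\dot u_t+F\bigr)\cdot D\zeta=0 .
\]
By density this holds for all $\zeta\in H^1(\Omega)\supset\HH(\Omega)$.
Theorem~\ref{thm:2} gives $[\dot u_t]_{C^\beta}\le C\|\rho_1-\rho_0\|_*$.

Suppose next that only the target density changes. The same argument applies to the
dual potentials, defined by $u_t^*(T_t(x))=c(x,T_t(x))-u_t(x)$, and gives
$[\dot u_t^*]_{C^\beta}\le C\|\rho_1^*-\rho_0^*\|_*$. Differentiating the definition
shows that $\dot u_t=-\dot u_t^*\circ T_t$. By \eqref{eq:decay} and \eqref{eq:basic},
$[T_t]_{C^\alpha}\le C$. So $[\dot u_t]_{C^{\alpha\beta}}\le C\|\rho_1^*-\rho_0^*\|_*$.
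In both cases $\int_\Omega\dot u_t=0$, and integration in $t$ proves \eqref{eq:stab}
with $\gamma=\alpha\beta$.

Finally we remove the smoothness. In case (i), approximate the domains by smooth
uniformly convex ones; the universal constants remain bounded. In case (ii), keep the
domains fixed. Extend each density by the value $\lambda$, mollify it, restrict it to
the approximating domain and normalise its mass. The new densities take values in
$[\lambda/2,2\Lambda]$. Their extensions by zero converge in $L^n(\R^n)$, and hence in
$\|\cdot\|_*$. The potentials are uniformly Lipschitz. By the stability of optimal plans
\cite[Theorem 5.20]{Vi} and the uniqueness of the potential on a connected domain, they
converge locally uniformly to $u_0$ and $u_1$. Thus \eqref{eq:stab} passes to the limit.
The last assertion of the theorem follows from Lemma~\ref{lem:norm}.
\end{proof}

\end{document}
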